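# 3d-3d Correspondence and Quiver Forms for Fibered Knot Complements

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct the $a$-deformed homological block $F_K(x,a,q)$ for every fibered knot $K\subset S^3$ and show that it is the generating series of a finite symmetric quiver whose nodes all have degree one in $x$. This gives, for every fibered knot complement, an abelian 3d $\mathcal N=2$ theory with 2d $\mathcal N=(0,2)$ boundary conditions whose half-index is $F_K$. At $a=q^N$ the series has coefficients in $\mathbb Z[q^{\pm1}]$ and resums the Melvin-Morton-Rozansky expansion. Among alternating knots, the fibered ones are exactly those with such a quiver form.

## 1 Introduction

In the 3d-3d correspondence [1], partition functions of complex Chern-Simons theory on a 3-manifold $M_3$ are computed by a 3d $\mathcal N=2$ theory $T[M_3]$. For a knot complement, the contribution of the abelian flat connection is the homological block $F_K(x,q)$ [2]. It is expected to resum the Melvin-Morton-Rozansky (MMR) expansion of the colored Jones polynomial, and to have a deformation $F_K(x,a,q)$ that does the same for the colored HOMFLY polynomial [3].

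Chung [4] showed that a quiver form is the half-index of an abelian theory with Dirichlet boundary conditions. For a general knot, the resulting Lagrangian descriptions rest on two conjectures. The first, that the HOMFLY generating function has a quiver form [5], was recently proved by Xiao and Gong [6]. The second, that $F_K$ has a quiver form [7, 8], has been verified only for particular knots and families. Other half-index realizations of $F_K$ have been worked out in examples [9].

For knot complements, even the existence of the series is a problem. For $SL(2,\mathbb C)$, Park's inverted state sum covers homogeneous braid knots [10] and fibered knots with few crossings [11]. His count of flow loops [12] covers the class of P-fibered knots [13]. The $SL(N,\mathbb C)$ state sum at fixed $N$ was studied in [14], and curve counts on fibered knot complements were expressed through flow loops in [15]. To our knowledge, existence for a general fibered knot was open even for $SL(2,\mathbb C)$.

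In this paper, we prove both the existence of $F_K(x,a,q)$ and its quiver form for all fibered knots. The main idea is to work at $a=q^{1-n}$, $n\geq1$. At these values we express the colored HOMFLY polynomial as a finite state sum on an arbitrary Heegaard diagram of the knot. On the diagram given by the fibration, the sum depends on $n$ only through $a$, and this defines $F_K$.

Several ingredients have precedents. The state sum is a braided analogue of Kuperberg's invariant and its sutured version [16], written in the style of the intersection models of Lawrence and Bigelow [17]. The graph that we attach to the monodromy plays the role of the knot holders in [12, 13]. Resolving cabled crossings into finitely many summation variables and then eliminating constraints is also the strategy of [6], where a form of (2.10) appears. We need this for graphs rather than links, so we give a complete derivation.

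The paper is arranged as follows. In section 2 we obtain quiver forms for knotted graphs. In section 3 we construct $F_K$ and the corresponding 3d $\mathcal N=2$ theory. In Appendix A we derive the MMR expansion, following the method of Rozansky [18]. In Appendix B we discuss non-fibered knots.

## 2 Quiver forms and knotted graphs

All series are formal power series in $x$. We write $(q)_m=(q;q)_m$ and $\chi(\ell)=(-1)^\ell q^{\ell(\ell-1)/2}$, so that
$$\chi(\ell+\ell')=\chi(\ell)\chi(\ell')q^{\ell\ell'},\qquad \sum_{j+k=m}\frac{\chi(k)z^k}{(q)_j(q)_k}=\frac{(z;q)_m}{(q)_m}.\tag{2.1}$$

### 2.1 Gaussian weights and half-indices

A *Gaussian weight* is a product of factors $\chi(\ell)^{\pm1}$, $q^\ell$ and $a^\ell$, where the $\ell$ are integer linear forms in the summation variables. By (2.1), $q^{\ell\ell'}$ is Gaussian. A *quiver form* is a series
$$\sum_{d_1,\dots,d_L\ge0}\frac{G(\mathbf d)\,x^{\mathbf h\cdot\mathbf d}}{\prod_i(q)_{d_i}},\qquad G(\mathbf d)=q^{\frac12\mathbf d\cdot C\cdot\mathbf d}\,a^{\mathbf s\cdot\mathbf d}(-q^{\frac12})^{\mathbf p\cdot\mathbf d},\tag{2.2}$$
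with $G$ Gaussian and integer degrees $h_i\ge1$. Every Gaussian weight has the displayed shape, with $C$ symmetric and $C,\mathbf s,\mathbf p$ integral.

We recall why (2.2) is a half-index [4, 19]. A Dirichlet $U(1)$ vector multiplet gives a sum over fluxes $d\in\mathbb Z$ with a factor $(q;q)_\infty^{-1}$. A chiral multiplet of charge $-1$ and R-charge $0$ with the deformed Dirichlet condition D$_c$ gives $(q^{1+d};q)_\infty$. The product is $1/(q)_d$ for $d\ge0$ and zero otherwise, and $C,\mathbf h,\mathbf s,\mathbf p$ are the effective Chern-Simons levels.

### 2.2 Quiver form for sums with constraints

Take finitely many variables $d_i\ge0$, called nodes, with degrees $h_i\ge0$. Take also finitely many pairs $\ell_\gamma^\pm$ of linear forms with non-negative integer coefficients. For Gaussian $G$, consider
$$\sum_{\mathbf d\,:\ \ell^+_\gamma(\mathbf d)=\ell^-_\gamma(\mathbf d)\ \forall\gamma}G(\mathbf d)\,x^{\mathbf h\cdot\mathbf d}\,\frac{\prod_\gamma(q)_{\ell_\gamma^+(\mathbf d)}}{\prod_i(q)_{d_i}}.\tag{2.3}$$
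We call a set of nodes *closed* if, for every $\gamma$, it contains a variable of $\ell_\gamma^+$ exactly when it contains a variable of $\ell_\gamma^-$. We assume that

$$\text{every non-empty closed set contains a node of positive degree.}\tag{$*$}$$

The support of a non-negative real solution of the constraints is closed. So $(*)$ implies that (2.3) has finitely many terms in each degree. We show that *under $(*)$, the sum (2.3) is a quiver form with all degrees equal to one.*

We use two identities. The first is
$$\frac{\delta_{m,m'}}{(q)_m}=\chi(m)\sum_{\substack{j+k=m\\ j'+k'=m'}}\frac{\chi(k)\chi(k')\,q^{kk'+(1-m)k+(1-m')k'}}{(q)_j(q)_k(q)_{j'}(q)_{k'}}.\tag{2.4}$$
By (2.1), the sum over $k'$ is $(q)_k/((q)_{m'}(q)_{k-m'})$ for $k\ge m'$ and zero otherwise. For $m\geq m'$ the sum over $k$ then gives
$$\chi(m')\,q^{(1-m)m'}\frac{(q^{1-m+m'};q)_{m-m'}}{(q)_{m'}(q)_{m-m'}},$$
which vanishes unless $m=m'$. This proves (2.4).

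Let the *charge* of a node be the vector formed by its degree and its coefficients in all $\ell^\pm_\gamma$. With (2.4) we can *split* a node of charge $u+u'$ into two nodes of charge $u$ and two of charge $u'$, provided that the new sum satisfies $(*)$.

The second identity is the $q$-Vandermonde formula. For compositions $\lambda,\mu$ of $m$,
$$\frac{(q)_m}{\prod_i(q)_{\lambda_i}\prod_j(q)_{\mu_j}}=\sum_t\frac{q^{\sum_{i<k,\,j<l}t_{il}t_{kj}}}{\prod_{i,j}(q)_{t_{ij}}},\tag{2.5}$$
where $t$ runs over non-negative integer matrices with row sums $\lambda$ and column sums $\mu$.

We remove one constraint in three steps.

1. There is a constraint $\gamma$ with a side, say $\ell^+_\gamma$, that contains no node of degree zero. Indeed, the set of all nodes of degree zero is either empty or not closed.

2. From the nodes in $\ell_\gamma^-$ we split off nodes of degree zero whose only charge is one unit in $\ell^-_\gamma$. We split off all such units from a node of positive degree, and all but one from a node of degree zero. Now $\ell_\gamma^-=\sum_jc_j$ is a sum of distinct nodes of degree zero, none of which occurs in $\ell_\gamma^+$. Condition $(*)$ holds throughout. A closed set of nodes of degree zero avoids $\ell^+_\gamma$, hence also $\ell^-_\gamma$, so it consists of unchanged nodes.

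3. The factor $(q)_{\ell^+_\gamma}/\prod_j(q)_{c_j}$ is a $q$-multinomial coefficient. Write $\ell^+_\gamma=\sum_i r_id_i$ and apply (2.5), with $\lambda$ listing each $d_i$ exactly $r_i$ times. This gives $r_i$ multinomial coefficients with top entry $d_i$, which further uses of (2.5) combine into one. Its numerator cancels $1/(q)_{d_i}$. Thus node $i$ is replaced by nodes $(i;j_1,\dots,j_{r_i})$, whose charge is the sum of those of $d_i,c_{j_1},\dots,c_{j_{r_i}}$. The $c_j$ and the constraint $\gamma$ disappear. The new nodes have positive degree, so $(*)$ still holds.

When no constraints remain, every set is closed, so all degrees are positive. Further splitting makes them equal to one.

### 2.3 Skein relations and symmetrizers

Put $\theta=a^{1/2}$. We evaluate a framed oriented link diagram, with $T$ the positive crossing, by
$$T-qT^{-1}=q-1,\qquad\text{positive curl}=\theta,\qquad\text{circle}=\frac{\theta-q\theta^{-1}}{q-1},$$
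and denote the value by $\langle\,\cdot\,\rangle$. Up to a framing factor, this is the HOMFLY polynomial with parameter $\tilde a=a/q$. Each value is even or odd in $\theta$, and switching or smoothing a crossing preserves the parity.

The relations have a standard vertex model. Take a space with ordered basis $u_i$ and numbers $\tau_i\in\{q,-1\}$, and set, for $i<j$,
$$T(u_i\otimes u_i)=\tau_i\,u_i\otimes u_i,\quad T(u_i\otimes u_j)=u_j\otimes u_i,\quad T(u_j\otimes u_i)=q\,u_i\otimes u_j+(q-1)\,u_j\otimes u_i.\tag{2.6}$$
Here $\theta^2=q\prod_j(\tau_j^2/q)$, and closing a strand on the right is the trace with weights $\theta\tau_i^{-1}\prod_{j<i}(q/\tau_j^2)$.

Let $e_m=\frac{(1-q)^m}{(q)_m}\sum_{\pi\in S_m}T_\pi$ be the symmetrizer, where $T_\pi$ is the positive permutation braid. It is idempotent and absorbs a crossing $T^{\pm1}$ as $q^{\pm1}$. Decomposing $S_m$ into double cosets gives
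$$(q)_m\,e_m=\sum_t\frac{\prod_i(q)_{\lambda_i}\prod_j(q)_{\mu_j}}{\prod_{i,j}(q)_{t_{ij}}}\;e_\mu T_t\,e_\lambda.\tag{2.7}$$
Here $t$ is as in (2.5), $e_\lambda=\bigotimes_i e_{\lambda_i}$, and $T_t$ is the shortest positive braid taking $t_{ij}$ strands from group $i$ to group $j$. Closing $k$ strands one at a time gives
$$(q)_{\ell+k}\operatorname{tr}_k e_{\ell+k}=(q/\theta)^k(aq^{\ell-1};q)_k\,(q)_\ell\,e_\ell.\tag{2.8}$$

We describe diagrams between two rows of symmetrizers, or *boxes*, by words. The letter $X_{ij}$ is a strand from bottom box $i$ to top box $j$. Earlier letters lie in front of later ones, and to their left within a box. Interchanging two adjacent letters gives, for $i<k$ and $j<l$,
$$\begin{gathered}X_{il}X_{ij}=qX_{ij}X_{il},\qquad X_{kj}X_{ij}=q^{-1}X_{ij}X_{kj},\qquad X_{kl}X_{ij}=X_{ij}X_{kl},\\ X_{il}X_{kj}=qX_{kj}X_{il}+(q-1)X_{ij}X_{kl}.\end{gathered}\tag{2.9}$$
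It follows that
$$X_{il}^mX_{kj}^{m'}=\sum_s\frac{q^{mm'-s}}{\chi(s)}\,\frac{(q)_m(q)_{m'}}{(q)_{m-s}(q)_{m'-s}(q)_s}\;X_{kj}^{m'-s}X_{ij}^sX_{kl}^sX_{il}^{m-s}.\tag{2.10}$$
Indeed, (2.9) gives the recursion $c_s(m+1)=q^{m'+s}c_s(m)-q^{m'-s}(1-q^{m'-s+1})c_{s-1}(m)$ for the coefficients, and those in (2.10) solve it. The same formula holds with $X_{il}\leftrightarrow X_{kj}$ and $q\to q^{-1}$, which changes the coefficient by a Gaussian weight.

Order the letters by increasing top index and then by decreasing bottom index. The two new letters in (2.10) lie strictly between the old ones. We can therefore sort any product of powers of letters by moving the least letter to the front, then the next, and so on. This takes a finite list of steps that does not depend on the exponents. The same holds for the reverse order, and with top and bottom interchanged.

### 2.4 Quiver form for knotted graphs

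Let $\Gamma\subset S^3$ be a directed ribbon graph whose vertices are boxes, with incoming edges at the bottom and outgoing edges at the top. A *flow* $\mathbf k$ assigns integers $k_p\ge0$ to the edges so that the incoming and outgoing totals at each vertex $v$ agree. We call this total $k_v$. Let $\Gamma(\mathbf k)$ have $k_p$ parallel strands on edge $p$ and $e_{k_v}$ in box $v$, and put
$$[\Gamma;\mathbf k]=\frac{\prod_v(q)_{k_v}}{\prod_p(q)_{k_p}}\,\langle\Gamma(\mathbf k)\rangle .$$
Take degrees $h_p\ge0$ with positive sum on every directed cycle, a Gaussian weight $G$, and an integer linear form $\Lambda$ such that every $\theta^{\Lambda(\mathbf k)}[\Gamma;\mathbf k]$ is even in $\theta$. We show that *the series*
$$\sum_{\mathbf k}G(\mathbf k)\,\theta^{\Lambda(\mathbf k)}\,x^{\mathbf h\cdot\mathbf k}\,[\Gamma;\mathbf k]\tag{2.11}$$
*is a quiver form with all degrees equal to one.*

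Place the boxes in a row and braid the edges around an axis by Alexander's procedure. Insert a bivalent box wherever an edge passes this row, which does not change $[\Gamma;\mathbf k]$. Now $\Gamma$ is the closure of a braid of bands from the row of boxes to itself.

We start with one node $k_p$ for each edge and the word $\prod_pX_{i(p),p}^{k_p}$, where $i(p)$ is the box at which $p$ starts. At each crossing of bands we sort the word so that the overpassing band is in front. The crossing then only interchanges two top indices. At the end of the braid we sort again and relabel each band by the box that it enters. Each use of (2.10) adds two constraints and three nodes, with exactly the factors allowed in (2.3).

Next we close the rightmost box $v$. We sort so that the word ends with powers $X_{vj}^{\mu_j}$, then $X_{iv}^{\lambda_i}$, then $X_{vv}^k$, where $i,j<v$. These strands lie behind all the others.

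- The last $k$ strands are closed by (2.8), which uses the factor $(q)_{k_v}$. Expanding $(aq^{\ell-1};q)_k$ by (2.1) adds one constraint and two nodes.
- The other $\ell=k_v-k$ strands form a curl through $e_\ell$, which gives $(\theta^\ell q^{\ell(\ell-1)})^{\pm1}$.
- By (2.7), $(q)_\ell e_\ell$ is a sum of words $\prod X_{ij}^{t_{ij}}$. This adds nodes $t_{ij}$, and one constraint for each $\lambda_i$ and each $\mu_j$.

The last constraints imply the flow condition at $v$. Repeating this for all boxes turns (2.11) into a sum (2.3), with an extra factor $\theta^{\Lambda+\sum_vk_v}$.

The model (2.6) with one basis vector and $\tau_1=q$ shows that $[\Gamma;\mathbf k]\ne0$. So the extra exponent is even on every flow. Flows generate a primitive sublattice, so on flows the exponent is twice an integer linear form, and the extra factor is Gaussian.

It remains to check $(*)$. Given a closed set $Y$, call a power of a letter *active* if its exponent contains a node of $Y$. A use of (2.10) preserves the sets of bottom indices and of top indices that carry an active power. Closing box $v$ does the same for indices below $v$, and forces $v$ to be active at the bottom exactly when it is active at the top.

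Hence a box has an outgoing edge in $Y$ exactly when it has an incoming edge in $Y$. If $Y$ contains an edge, it contains a directed cycle and thus a node of positive degree. If it contains no edge, no power is ever active and $Y$ is empty. This proves $(*)$, and section 2.2 applies.

## 3 Homological blocks for fibered knot complements

Let $K$ be a fibered knot of genus $g$ with monodromy $\varphi$, and let $P_r(a,q)$ be its reduced, zero-framed $\mathcal S^r$-colored HOMFLY polynomial. We write
$$D(x)=\det(1-x\varphi_*)=\epsilon\,x^g\Delta_K(x),\qquad \Pi_N(x)=(\epsilon x^g)^{N-1}q^{\kappa N(N-1)/2},$$
where $\Delta_K$ is the Alexander polynomial and $\epsilon=\pm1$.

**Main result.** *There are a unique integer $\kappa$ and a unique series $F_K(x,a,q)\in1+x\,\mathbb Q(q)[a^{\pm1}][[x]]$ satisfying (i) below, and they also satisfy (ii)–(iv).*

- **(i)** *For integers $N\le0$ and $r\ge1-N$, $F_K(x,q^N,q)$ is a polynomial in $x$, and $P_r(q^N,q)=\Pi_N(q^r)F_K(q^r,q^N,q)$.*
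- **(ii)** *$F_K$ is a quiver form (2.2) with $h_1=\dots=h_L=1$.*
- **(iii)** *Any recursion $\sum_k\mathcal A_k(q^r,a,q)P_{r+k}=0$ with polynomial coefficients implies $\sum_k\mathcal A_k(x,a,q)(a/q)^{gk}F_K(q^kx,a,q)=0$.*
- **(iv)** *For $N\ge2$, $F_K(x,q^N,q)\in\mathbb Z[q^{\pm1}][[x]]$. There are $R_j\in\mathbb Q[x,N]$ with $R_0=1$ such that, as series in $\hbar=\log q$ and for all $r\geq 0$,*
$$F_K(x,q^N,q)=\sum_{j\ge0}\frac{R_j(x,N)\,\hbar^j}{D(x)^{N-1+2j}},\qquad P_r(q^N,q)=\Pi_N(q^r)\sum_{j\ge0}\frac{R_j(q^r,N)\,\hbar^j}{D(q^r)^{N-1+2j}}.\tag{3.1}$$

Properties (iii) and (iv) identify $F_K$ with the positive expansion of the reduced homological block of [2, 3], and $\Pi_N$ with its prefactor.

### 3.1 State sum on a Heegaard diagram

In sections 3.1–3.3, $K$ is any oriented knot, $n\ge1$, and $\theta=q^{(1-n)/2}$. Let $V$ be the model (2.6) with $n$ basis vectors and all $\tau_i=-1$. On $V^{\otimes k}$ the projector $e_k$ has rank $\binom nk$. We call $n$ parallel strands through $e_n$ a *cable*, and we use three consequences.

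- A diagram containing $e_k$ with $k>n$ vanishes.
- A positive full turn of a strand around a cable gives $q^{n-1}=\theta^{-2}$. This is the Jucys-Murphy eigenvalue for the shape $(n,1)$, the only shape that survives.
- Twisting, crossing or reconnecting cables gives a scalar. A closed cable is $(-1)^n$ by (2.8), and a curl or a half twist is $\theta^{-n}$. So these scalars are products of $(-1)^n$ and $\theta^{\pm n}$.

A *constant* will mean a factor $(\pm x^e\theta^{e'})^n$ whose sign and integer exponents do not depend on $n$. We write $Z_n\doteq Z_n'$ if $Z_n'(x)$ is a constant times $Z_n(a^\eta x)$, for an integer $\eta$ independent of $n$.

#### Evaluation of surface braids

Let $(H,\alpha,\beta,z,w)$ be a doubly pointed Heegaard diagram of $K$, of genus $g_H$. The curves $\alpha_i$ bound disks in a handlebody $U_\alpha$ below a collar $H\times[0,1]$, and the $\beta_j$ bound disks in a handlebody $U_\beta$ above it. The knot avoids these disks and meets $H$ at $z$ and $w$. Seen from above, a counterclockwise exchange of two points is the crossing $T$.

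Orient the curves and put a mark on each. We consider braids $\xi$ in the collar that start with a row of $n$ points along each $\alpha_i$ at its mark, and end with such a row on each $\beta_j$. We close them with fixed cables from the $\beta$-marks to the $\alpha$-marks. The cables cross the collar vertically, at points that we call *cable points*.

Let $H^\circ$ be $H$ without $z$, $w$ and the cable points. For $\xi$ in $H^\circ$, framed by a nowhere vanishing vector field $\mathsf v$ on $H^\circ$, put
$$\operatorname{ev}(\xi)=x^{-\operatorname{lk}(\xi)}\,\theta^{\omega(\xi)}\,\langle\text{closure of }\xi\rangle .$$
Here $\operatorname{lk}$ and $\omega$ are integer 1-cocycles on $H^\circ$, and $\operatorname{lk}$ represents the linking number with $K$.

Suppose that at the start of $\xi$ one point runs once around a push-off $\delta$ of $\alpha_i$. Contract this loop across the disk bounded by $\delta$. The strand passes through cables $I(\delta)$ times, where a cable counts positively if it goes from the right of $\delta$ to its left. One curl remains. In the framing by the normal of $\delta$, the curl is positive if the point came to $\delta$ from the right and negative if it came from the left. So ev is multiplied by
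$$\theta^{\,\omega(\delta)+\operatorname{rot}(\delta)-2I(\delta)\pm1},$$
where $\operatorname{rot}$ counts the counterclockwise turns of $\mathsf v$ relative to the tangent.

One cable ends on $\alpha_i$, so the left and right push-offs have $I_R=I_L+1$. A point that approaches either push-off from the side away from $\alpha_i$ therefore gives $\theta^{f(\alpha_i)}$, where
$$f(\alpha_i)=\omega(\alpha_i)+\operatorname{rot}(\alpha_i)-I_L-I_R.\tag{3.2}$$

A *rotation* moves the front point of the row around $\alpha_i$ to the rear. If the rear point runs around the left push-off, the factor is $\theta^{f+2}$. This loop consists of $n-1$ negative crossings, which $e_n$ absorbs as $\theta^2$, followed by a rotation. So a rotation also gives $\theta^{f(\alpha_i)}$. Reversing all strands and the orientation of $H$ interchanges $\alpha$ and $\beta$, and defines $f(\beta_j)$.

We call ev *flat* if

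- $f$ vanishes on all $\alpha_i$ and $\beta_j$,
- a loop around a cable point contributes $\theta^0$,
- a loop around $w$ contributes an even power of $\theta$.

These conditions do not involve $n$. Since $H_1(S^3)=0$, the loops in this list form a basis of $H_1(H^\circ)$, so a suitable $\omega$ makes ev flat. A flat evaluation depends only on the braid in $H\setminus\{z,w\}$.

Changing the cables or $\mathsf v$ multiplies ev by a constant and by $\theta$ to the power of a cocycle, namely a linking or winding number. Between two flat evaluations, this cocycle vanishes on all basis loops except the one around $w$. It is thus an even multiple of $\operatorname{lk}$, and flat evaluations agree up to $\doteq$.

For generic $a$, the parity of $\operatorname{ev}(\xi)$ in $\theta$ is unaffected by inserting crossings. For $n\geq2$ it therefore depends only on the homology class of $\xi$. The factors of the basis loops were computed by isotopies, curls and crossing changes, and the crossing changes contributed even powers of $\theta$. Hence *for flat ev, all braids have the same parity.*

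#### The state sum and its invariance

A *state* $\mathbf k$ assigns integers $k_p\ge0$ to the points $p\in\alpha\cap\beta$, with total $n$ on every curve. It determines a braid $\xi(\mathbf k)$ in three steps:

1. Slide the points along the $\alpha$-curves, cut at their marks, until $k_p$ of them lie near each $p$.
2. Turn each group counterclockwise by a quarter turn onto the $\beta$-curve.
3. Slide the points along the cut $\beta$-curves to the marks.

With $\epsilon_p$ the intersection sign and ev flat, we define
$$Z_n=(q)_n^{\,g_H}\sum_{\mathbf k}\ \prod_p\frac{\epsilon_p^{k_p}}{(q)_{k_p}}\ \operatorname{ev}(\xi(\mathbf k)).\tag{3.3}$$
Moving a mark or reversing a curve changes the braids by rotations, and $Z_n$ by at most a constant.

Identity (2.7) has the following meaning here. Let parallel arcs, or *lanes*, carry symmetrized groups of $\lambda_i$ points. Let them be crossed by arcs that receive symmetrized groups of $\mu_j$ points, and turn $t_{ij}$ points at each crossing. This motion is isotopic to the following one:

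1. Line up the groups on a single lane, by turning them counterclockwise onto a transversal, gathering them, and turning back clockwise.
2. Apply $T_t$.
3. Turn $\mu_j$ points at the $j$-th crossing.

The crossings in step 2 are positive because a group from a lane further to the right starts behind and overtakes on the right. By (2.7), the sum over $t$ with weights $\prod(q)_{\lambda_i}/\prod(q)_{t_{ij}}$ replaces the lanes by one lane carrying $e_m$, with weight $(q)_m/\prod(q)_{\mu_j}$. We call this *fusion*.

Any two doubly pointed diagrams of $K$ are related by isotopies, handle slides and stabilizations away from $z,w$ [20, Prop. 2.15]. We check each move.

*Isotopy.* Suppose that a bigon is created, with labels $k,k'$ at its corners. Straighten the bigon. At one corner this undoes the quarter turn, and at the other it completes a positive half twist, which is absorbed as $q^{k'(k'-1)/2}$. The corners have opposite signs. For fixed $k+k'$ the terms are therefore proportional to $\chi(k')/((q)_k(q)_{k'})$. By (2.1) they cancel unless $k=k'=0$.

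*Handle slide.* Let $\alpha_1$ slide over $\alpha_2$. After an isotopy, the connecting band misses $\beta$ and joins the two curves just behind their marks. An inverse rotation along the new curve is a loop around a push-off of $\alpha_2$, approached from outside, followed by an inverse rotation along $\alpha_1$. So the same ev is flat for the new diagram. States with no points on the push-off reproduce the old sum. The states with $m>0$ points on it sum, by fusion, to diagrams containing $e_{n+m}$, and these vanish. Slides of $\beta$-curves follow by symmetry.

*Stabilization.* By sliding old curves over the new ones, we may place the new handle next to $z$. The new intersection point has label $n$. With a short cable it gives a split closed cable, which is a constant. A flat evaluation of the new diagram restricts to one of the old diagram.

Thus *$Z_n$ is an invariant of $K$ up to $\doteq$.*

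### 3.2 Heegaard diagrams from open books

Let $\Sigma$ be a page of an open book of $S^3$ with monodromy $\varphi$. Take disjoint oriented arcs $A_i$ and disjoint oriented arcs $B_j$ in $\Sigma$, such that $A_i$ meets only $B_i$, in one positive point $c_i$. Let $U_\beta$ be a thickening of $\Sigma$. The flow around the open book enters it through a face $\Sigma_+$ and leaves through a face $\Sigma_-$. We consider diagrams on $H=\Sigma_+\cup\Sigma_-$ in which

- $\beta_j$ is the double of $B_j$,
- $\alpha_i$ consists of $A_i\subset\Sigma_-$ and $\varphi(A_i)\subset\Sigma_+$, and bounds the disk swept out by $A_i$.

We orient the curves as the arcs on $\Sigma_+$. Then $c_i\in\Sigma_-$ has sign $-1$ in $H$. A state consists of labels $k_p$ at the points $p\in\varphi(A_i)\cap B_j$ and labels $n-m_i$ at the $c_i$. Here $m_i$ is both the total on $\varphi(A_i)$ and the total on $B_i$. So $\mathbf k=(k_p)$ is a flow on the graph with an edge $i\to j$ for each such $p$.

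Put the marks next to $c_i$, so that the counterclockwise quarter turn about $c_i$ takes the mark of $\alpha_i$ to that of $\beta_i$. Run the cable back alongside the strands through $c_i$. Push all strands into the disks bounded by the curves. This can be done in the same way for all states, because the positions of $n$ points on an interval form a contractible set.

The $n-m_i$ strands through $c_i$ are now the loops of a partial trace, and (2.8) gives
$$(-1)^{n-m}\frac{(q)_n}{(q)_{n-m}}\operatorname{tr}_{n-m}e_n=\theta^{-m}q^{-m(m-1)/2}\,(q)_m\,e_m .$$
The remaining $m_i$ strands follow the cable through a right-handed quarter twist. The factor $q^{-m(m-1)/2}$ is a left-handed half twist, so together they make a clockwise quarter turn in $\Sigma$.

What remains is a closed braid $\zeta(\mathbf k)$ in the open book. A symmetrized row of $m_i$ points on $A_i$ is carried by the flow to $\varphi(A_i)$ and spread along it. Each group turns counterclockwise onto its arc $B_j$. The groups gather at $c_j$ and turn clockwise onto $A_j$. We obtain
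$$Z_n\doteq\sum_{\mathbf k}\theta^{\Lambda(\mathbf k)}\,x^{-\operatorname{lk}(\zeta(\mathbf k),K)}\,\prod_i(q)_{m_i}\prod_p\frac{\epsilon_p^{k_p}}{(q)_{k_p}}\ \langle\zeta(\mathbf k)\rangle.\tag{3.4}$$
The integer linear form $\Lambda$ collects $\omega$, the factors $\theta^{-m_i}$, and the framing of the individual strands. It does not depend on $n$. The restriction $m_i\le n$ can be dropped, since the other terms vanish. So the right side depends on $n$ only through $\theta$. By the parity statement in section 3.1, every term is even in $\theta$, like the term $\mathbf k=0$.

### 3.3 Braid closures and the colored HOMFLY polynomial

Let $K$ be the closure of a braid $\varphi$ with $b$ strands and writhe $\operatorname{wr}$. Take $\Sigma$ to be a disk with $b$ holes in a horizontal row. The arc $A_i$ runs from the bottom edge clockwise around hole $i$ and back. The arc $B_j$ runs up from hole $j$ to the top edge.

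We use the curves of section 3.2, except that $\alpha_1$ is the rim of the first hole, with $z\in\Sigma_-$ and $w\in\Sigma_+$ next to it. The $\alpha$-disks cut $U_\alpha$ into a chain of $b$ chambers, one around each strand, so this is a diagram of $K$. The curve $\alpha_1$ meets only $\beta_1$, and only once. This point contributes a constant and forces $m_1=0$ in (3.4).

#### The linear form $\Lambda$

Let $\mathsf v$ be the projection to $H$ of a constant horizontal field. It has two zeros of index $-1$ on each rim and two of index $+1$ on the outer edge. Move the zeros on rim $i$ to the $i$-th cable point. For $i\geq2$ we do this in the same way at each hole, and put the cable point on the side of $A_i$ that contains the hole. Move the right outer zero along the top edge to the left one, and then both along $\Sigma_-$ to $z$.

A loop around a cable point gives $\theta^{2}$ from the cable and $\theta^{-2}$ from the framing, as required.

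For $\varphi=1$ and $i\ge2$, the curve $\alpha_i$ bounds a one-holed torus containing one zero of index $-2$. With the boundary orientation, the Poincaré-Hopf theorem gives $\operatorname{rot}=-1$, while $I_L=-1$ and $I_R=0$. So (3.2) vanishes with $\omega(\alpha_i)=0$. The same holds for every $\varphi$, since $\varphi(A_i)$ and $A_i$ have the same turning number in the plane.

We make $f(\beta_j)$ vanish by a cocycle dual to rim $j$, and $f(\alpha_1)$ by a cocycle dual to the short arc from $z$ to $w$. The latter is even, since $\operatorname{rot}(\alpha_1)$ and $I_L+I_R$ are odd. So ev is flat.

Let the strands return along $\beta_j$ over the top edge, so that they meet neither cocycle. On $\Sigma_+$ the field $\mathsf v$ gives the blackboard framing, and the rest of each strand's path is the same for all $i,j$. Hence, for blackboard-framed $\zeta(\mathbf k)$, we have $\Lambda=\nu\sum_im_i$, with an integer $\nu$ that is independent of $b$ and $\varphi$.

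#### The braid group representation

Put $y=x^{-1}$. Let $\rho(\varphi)$ be the sum of the open braids described before (3.4), with arbitrary numbers of points at the start and the end, and with symmetrizers at both ends. The weights are $\prod_i(q)_{m_i}\prod_p\epsilon_p^{k_p}/(q)_{k_p}$, where $m_i$ are the starting numbers. Each strand also carries $y$ to the power of its total winding around the holes, measured after joining its ends to the bottom edge along the left legs of the $A_i$.

The bigon computation shows that $\rho(\varphi)$ depends only on the braid $\varphi$. Isotope the arcs $\varphi(A_i)$ into parallel copies of the $A_j$, one for each intersection with $B_j$, joined near the bottom edge. Applying a second braid $\psi$ and fusing the parallel copies of $\psi(A_j)$ gives $\rho(\psi\varphi)=\rho(\psi)\rho(\varphi)$.

The positive generator $\sigma$ takes $A_1$ to $A_2$ and $A_2$ to $A_2^{-1}A_1A_2$. Start with $k$ points on $A_1$ and $l$ on $A_2$. The $l$ points split into groups $s',l-s,s''$ along $\sigma(A_2)$, where $s=s'+s''$. The first two groups carry a factor $y$ per point. The first group has sign $-1$, makes a positive half turn, and passes in front of the second, which gives $\chi(s')q^{s'(l-s)}$. Summing over $s'$ by (2.1), we find
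$$\rho(\sigma)=\sum_s y^{l-s}\,(yq^{l-s};q)_s\,\frac{(q)_l}{(q)_s(q)_{l-s}}\,E_s,\qquad E_s=X_{12}^kX_{21}^{l-s}X_{22}^s.\tag{3.5}$$

The closure of $\sigma$ is the unknot. For it, (3.4), (3.5) and (2.8) give
$$\sum_{l=0}^n\theta^{(\nu-1)l}\,q^l\,\frac{(y;q)_l\,(q^{-n};q)_l}{(q)_l}.$$
By invariance this is a monomial in $y$. It equals $1$ at $y=1$ and has top term $\theta^{(\nu-1)n}y^n$, so $\nu=1$. As a check, for $\nu=1$ the $q$-Chu-Vandermonde formula sums it to $y^n$.

#### Comparison with the R-matrix

Add to $V$ a last basis vector $u_*$ with $\tau_*=q$. The resulting model $W$ has curl factor $\theta_W=q^{1/2}\theta$ and computes the HOMFLY polynomial at $a=q^{1-n}$. Let $r\ge n$.

The space $e_rW^{\otimes r}$ is the direct sum of copies of $e_kV^{\otimes k}$, padded with $r-k$ factors $u_*$. A vector in the tensor product of two such spaces is given by the word $X_{11}^kX_{22}^lX_{31}^{r-k}X_{32}^{r-l}$, where bottom box 3 holds the vectors $u_*$.

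To apply the crossing of two $\mathcal S^r$-colored strands, we use (2.10) on the middle two factors and interchange the top indices. Reordering by (2.9) gives $q^{(r-k-s)(r-l)}E_sX_{31}^{r-l+s}X_{32}^{r-k-s}$. So the crossing acts as
$$q^{r(r-k)}\sum_s(-1)^sq^{-s(r-l)-s(s+1)/2}\,\frac{(q)_{r-k}}{(q)_{r-k-s}}\,\frac{(q)_l}{(q)_s(q)_{l-s}}\,E_s .$$
Divide the vectors by $(q)_{r-k}(q)_{r-l}$ and put $x=q^r$. The operator becomes $q^{r^2}$ times (3.5), with $y^k$ in place of $y^{l-s}$. Conjugation by $y^{\sum_i i\,m_i}$ removes this last difference.

Closing a strand gives the weight $(q/\theta_W)^r\theta^{m_i}$ times the closure in the model $V$. We leave the first strand open in the state $u_*^{\otimes r}$ and divide by the framing factor $(\theta_W^rq^{r(r-1)})^{\operatorname{wr}}$. Since $q/\theta_W=q^{n/2}$,
$$P_r(q^{1-n},q)=x^{n(\operatorname{wr}+b-1)/2}\sum_{\mathbf m\,:\,m_1=0}\theta^{\sum_im_i}\,\big\langle\text{closure of }\rho(\varphi)_{\mathbf m\to\mathbf m}\big\rangle,\qquad x=q^r.\tag{3.6}$$
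The sum is (3.4) with $\nu=1$, and $\operatorname{wr}+b-1$ is even for a knot. Thus *up to $\doteq$, the state sum on any diagram of $K$ is the colored HOMFLY polynomial at $a=q^{1-n}$.* For $n=1$, $\rho$ is the exterior algebra of the Burau representation, and (3.6) is the known formula $P_r(1,q)=\Delta_K(q^r)$.

### 3.4 3d $\mathcal N=2$ theory for a fibered knot complement

Now let $K$ be fibered, and present its fiber $\Sigma$ as a disk with $2g$ bands. Let $B_j$ be the cocores of the bands. Let $A_i$ be the cores, extended disjointly to an interval $J\subset\partial\Sigma$. The interval $J$ misses $\beta$ and its complement in $K$ misses $\alpha$. So section 3.2 gives a diagram of $K$, with $\{z,w\}=\partial J$.

Each edge $p$ goes once around the open book. We orient $K$ so that it contributes $x^{k_p}$, which does not affect $P_r$. The diagram $\zeta(\mathbf k)$ is $\Gamma(\mathbf k)$ for a fixed graph $\Gamma$, except for framings and half twists of the edges. An edge has an odd number of half twists exactly when it reverses the order of its strands, that is, when $\epsilon_p=-1$. So the half twists and signs combine into powers of $\chi(k_p)$.

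Thus (3.4) is a series (2.11) with all $h_p=1$. We define $F_K(x,a,q)$ to be this series for generic $a$, after the shift $x\to a^\eta x$ that matches it with (3.6). Section 2.4 gives (ii). Section 3.3 gives
$$P_r(q^{1-n},q)=(\pm x^e\theta^{e'})^n\,F_K(x,q^{1-n},q),\qquad x=q^r,\quad r\ge n\geq 1,$$
where the sum for $F_K$ terminates.

For $n=1$ we have $T=-1$ and $\theta=1$, and a circle is $-1$. The sum then runs over sets of disjoint cycles and equals $D(x)$. Comparison with $\Delta_K$ shows that $e=-g$ and that the sign is $\epsilon$. This is (i), with $N=1-n$ and $\kappa=-e'$.

A Laurent polynomial in $a$ is determined by its values at $a=q^{1-n}$. So $F_K$ is unique, and (i) implies (iii). Property (iv) is proved in Appendix A.

Let $(C,\mathbf s,\mathbf p)$ be the data in (ii). By the dictionary of [4], $F_K(x,a,q)$ is the half-index of the theory with

- gauge group $U(1)^L$, with the $\mathcal D$ boundary condition on all vector multiplets,
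- one chiral multiplet of charge $-1$ and R-charge $0$ for each $U(1)$ factor, with the D$_c$ boundary condition,
- UV Chern-Simons levels $C_{ij}-\frac12\delta_{ij}$ among the gauge factors,
- UV mixed levels $1$, $s_i$ and $p_i-\frac12$ between the $i$-th factor and $U(1)_x$, $U(1)_a$ and $U(1)_R$.

The theory $T[M_K^{(\tilde a)}]$ of [4] is obtained by $p_i\to p_i+2s_i$. The theory for $SL(N,\mathbb C)$ with symmetric representations is obtained by dropping $U(1)_a$ and taking $p_i\to p_i+2Ns_i$. In particular, the theory $T^p[S^3\backslash K]$ that enters the surgery construction of [4] exists for every fibered knot.

As in [4], the theory is identified through its half-index. The quiver is in general far from minimal. We do not treat the balanced expansion or the $t$-refinement.

#### Trefoil knot

As a check, we evaluate (3.3) on the genus one diagram of a trefoil. Here $\beta$ crosses $\alpha$ in a zigzag with signs $+,-,+$, and the two bigons contain $z$ and $w$. Give the three points labels $n-k-l$, $k$ and $l$. The bigon computation gives the factor $\chi(k)$.

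The indices of $\mathsf v$ sum to $2-2g_H$, and the cables contribute $\theta^{2g_H}$. So the counterclockwise loops around $z$ and $w$ have product $a$, and up to $\doteq$ and the orientation of $K$ we may take them to be $ax$ and $x^{-1}$. Then
$$Z_n\doteq\sum_{k,l}\frac{(q)_n\,\chi(k)\,(ax)^k(ax^2)^l}{(q)_{n-k-l}(q)_k(q)_l}=\sum_{m\ge0}(qx)^m\,\frac{(a/q;q)_m\,(x;q^{-1})_m}{(q)_m}.$$
In the second step we put $m=k+l$ and used (2.1) together with $(q)_n/(q)_{n-m}=\chi(m)^{-1}(q/a)^m(a/q;q)_m$. This is the known block of the left-handed trefoil [3, 7].

## Appendix A: Perturbative expansion

We prove (iv). Let $N\ge2$, and take the model (2.6) with $N-1$ basis vectors and all $\tau_i=q$. Put $\Gamma$ in the closed braid form of section 2.4. Sorted words in the $X_{ij}$, with bottom box $i$ holding the vectors $u_i$, form a basis of the state spaces. We identify them with monomials in commuting variables.

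Then $F_K(x,q^N,q)$ is the trace of a finite product of operators. These are the splittings (2.7), the exchanges (2.10), relabelings, and diagonal weights. Their entries are Laurent polynomials in $q^{1/2}$ with integer coefficients. Since the coefficients of $F_K(x,q^N,q)$ lie in $\mathbb Q(q)$, they lie in $\mathbb Z[q^{\pm1}]$.

At $\hbar=0$ each operator is a linear substitution of the variables. Its $\hbar^j$ coefficient is this substitution composed with degree-preserving differential operators of total order at most $2j$. There are two reasons for this.

- The $\hbar^j$ coefficients of $q^{\text{quadratic}}$ and of $(q)_m/((-\hbar)^m m!)$ are polynomials of degree at most $2j$ in the exponents.
- The $s$-th term of (2.10) starts with $\hbar^s$ times an operator of order $2s$.

The product of the substitutions is $1_{N-1}\otimes M(x)$, where $M(x)$ is the signed and $x$-weighted adjacency matrix of $\Gamma$. This matrix does not depend on $N$, and $\det(1-M(x))=D(x)$. By MacMahon's theorem, the trace at $\hbar=0$ is $D(x)^{1-N}$.

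Inserting a differential operator of order $k$ amounts to inserting a further linear substitution and differentiating at most $k$ times in its entries at the identity. Each derivative of the inverse determinant brings at most one factor $(1-M)^{-1}$. Hence
$$R_j=D^{N-1+2j}\,[\hbar^j]F_K(x,q^N,q)$$
is a polynomial in $x$, of degree bounded independently of $N$.

The coefficients of $F_K$ lie in $\mathbb Q(q)[a^{\pm1}]$, so each coefficient of $R_j$ is a polynomial in $N$. Therefore $R_j\in\mathbb Q[x,N]$, and the first formula in (3.1) holds for all integers $N$. By (i), the second formula holds for $N\le0$ and $r\ge1-N$.

The $\hbar$-coefficients of both sides of the second formula are polynomials in $(r,N)$. On the right this follows from $\Pi_ND^{1-N}=q^{\kappa N(N-1)/2}\Delta_K^{1-N}$ and $\Delta_K(1)=1$. On the left they are values of the $\mathfrak{gl}_N$ weight system on $\mathcal S^r$, and normal ordering the generators $x_i\partial_j$ shows that these are polynomial. The pairs $(r,N)$ with $N\le0$ and $r\ge1-N$ are Zariski dense, so the formula holds for all $r$ and $N$.

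## Appendix B: Remarks on non-fibered knots

Some condition on $K$ is necessary. Suppose that the $SL(2,\mathbb C)$ block of $K$, normalized to start with $1$, is a quiver form (2.2) at $a=q^2$. Agreement with the MMR expansion requires its coefficients to be regular at $q=1$, with limit $cx^{-d}/\Delta_K(x)$. Here $cx^{-d}$ is the lowest term of $\Delta_K$.

By [21, Thm. 9], a quiver form with any symmetric integer matrix is a product $\prod_{k\ge1}\prod_j(q^jx^k;q)_\infty^{\Omega_{k,j}}$. The $\Omega_{k,j}$ are integers, and finitely many are non-zero for each $k$. With $\Omega_k(q)=\sum_j\Omega_{k,j}q^j$, the logarithm of the product is
$$-\sum_{k,m\geq 1}\frac{\Omega_k(q^m)\,x^{km}}{m(1-q^m)}.$$
Regularity at $q=1$ gives $\Omega_k(1)=0$, by induction on $k$. The limit is then a product of integer powers of $1-x^k$. Hence $\Delta_K/c$ has integer coefficients, and $\Delta_K(1)=1$ forces $c=\pm1$.

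So a knot such as $5_2$ has no quiver form in which all nodes have positive degree. This agrees with the special role of nodes of degree zero for non-fibered knots noted in [8].

An alternating knot with $c=\pm1$ is fibered [22]. Together with section 3, this shows that *an alternating knot has a homological block of the form (2.2) if and only if it is fibered.* We do not decide the case of non-alternating, non-fibered knots with monic Alexander polynomial.
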